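# Regular maps to spheres and Pfister forms

Claude

*Autonomous unpublished manuscript*

**Introduction**

The aim of this paper is to find the dimensions n in which every smooth map from a compact nonsingular real algebraic set X of dimension n to the unit sphere $S^n$ is a limit of regular maps. We show that this holds for all such X *if and only if n + 1 is a power of* 2. For every other n, a regular map from the torus $T^n=(S^1)^n$ to $S^n$ has even degree.

For n even, the failure was known: Bochnak and Kucharz [3] proved that regular maps $T^n\to S^n$ are then null-homotopic, after the work of Loday [10] on polynomial maps. The real problem is a factor 2 in odd dimensions. If n is odd and X is connected and orientable, their results [3], [4] leave two possibilities. Either all smooth maps $X\to S^n$ are limits of regular maps, or only those of even degree are. For n = 1 the first possibility always holds. Whether the second one can occur was left open in [4] and, to our knowledge, has not been decided since. We find that it never occurs for n = 3, 7, 15, 31, …, and that it does occur for n = 5, 9, 11, 13, 17, …. In the latter dimensions an example diffeomorphic to $S^n$ is the hypersurface

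$$\frac{x_0^2}{1+x_0^2}+\dots+\frac{x_n^2}{1+x_n^2}=\frac12 .$$

If n + 1 is a power of 2, we prove more, with no restriction on the dimension of X. A smooth map $X\to S^n$ is a limit of regular maps exactly when its framed cobordism class contains a nonsingular algebraic subset. Together with a theorem of Benoist, this implies that *every element of every stable homotopy group of spheres is represented by a regular map between spheres*. The earlier results known to us concern low stems, the image of the J-homomorphism and classes divisible by 2 (see [4]).

The method has a loose parallel in Karoubi's paper [8]. There, a loss by a power of 2 is controlled by multiplying with a universal "Bott element" and testing the result in topology over **R**. The filtration given by the powers of this element is then compared with the finer one coming from Pfister forms and Milnor's K-groups. Both steps have counterparts here. In the first section we correct an approximate map to the sphere by multiplying it with a universal matrix. In the second we use the filtration by the powers of the class ω of the Milnor symbol {−1}. Bott elements alone settle the cases n = 1, 3, 7 and n ≡ 1 mod. 4 (see 1.5 and 2.7), and the passage to Pfister forms and to ω gives the complete answer.

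## 1. Construction of regular maps when n + 1 is a power of 2.

**1.1.** We first fix the terminology, for which the reference is [2]. A *variety* is a compact nonsingular real algebraic set of pure dimension. A function on a variety X is *regular* if it is a quotient of polynomials whose denominator has no zero on X. These functions form a Noetherian ring $\mathcal R(X)$. Its maximal ideals are the points of X and its local rings are regular.

Limits of smooth maps are taken in the $C^\infty$ topology. By the Weierstrass theorem, polynomials are dense among continuous functions and among smooth functions on X. We write $\langle\ ,\ \rangle$ and $|\ |$ for the Euclidean scalar product and norm.

**1.2. THEOREM** (Bochnak and Kucharz [4])**.** *A smooth map $f:X\to S^n$ is a limit of regular maps if and only if it is homotopic to a regular map.*

*Proof.* We recall an argument for the sake of completeness. Necessity is clear. For the converse, subdivide a smooth homotopy into small steps. It is then enough to treat two smooth maps g and g′ which are nowhere antipodal, g being a limit of regular maps $g_k$.

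Let $\sigma_v(x)=x-2\langle x,v\rangle v/|v|^2$ be the reflection defined by a nonzero vector v. For v = g + g′ we have $g'=-\sigma_v(g)$. If $v_k$ are polynomial maps converging to v, the maps $-\sigma_{v_k}(g_k)$ are regular for k large and converge to g′.

**1.3.** By Pontryagin's construction [11], the homotopy classes of maps $X\to S^n$ correspond to the cobordism classes of framed closed submanifolds of codimension n in X. We shall use this in the following form.

Let Z be such a submanifold. Let $\xi:X\to\mathbf R^n$ be a smooth map which vanishes on Z and has rank n along Z, so that dξ is a framing of Z. The set $Z'=\xi^{-1}(0)\setminus Z$ is closed. Choose a continuous function γ which is positive on Z and negative on Z′. Then

$$(\xi,\gamma):X\longrightarrow \mathbf R^{n+1}\setminus\{0\}$$

defines a homotopy class of maps to $S^n$, which we denote by [Z, ξ]. It does not depend on γ, since the admissible functions form a convex set. If γ is smooth, the point (0, 1) is a regular value of the normalized map. Its fiber is Z, framed by a positive multiple of dξ. Therefore [Z, ξ] is the class associated to (Z, dξ).

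The universal matrix mentioned in the introduction is given by the next lemma, a local form of Pfister's multiplicativity theorem [12].

**1.4. LEMMA.** *Let $n+1=2^s$ and let $\mathcal O$ be the ring of real rational functions in $t=(t_1,\dots,t_n)$ which are defined at the origin. There is a square matrix B of size n + 1 over $\mathcal O$ such that*

$${}^tB\,B=(1+|t|^2)\cdot 1\qquad\text{and}\qquad B(0)=1 .$$

*Proof.* We show by induction on the power of two m that, for every $v\in\mathcal O^m$ with v(0) ≠ 0, there is a matrix B of size m with ${}^tB\,B=|v|^2\cdot 1$. For m = 1 we take B = v.

Let now $v\in\mathcal O^{2m}$. A constant orthogonal matrix does not change $|v|^2$, so we may assume that $v=(v_1,v_2)$ with both $v_1(0)$ and $v_2(0)$ nonzero. The elements $\alpha_i=|v_i|^2$ are then units of $\mathcal O$. By induction, there are matrices $B_i$ with ${}^tB_iB_i=\alpha_i\cdot 1$. They are invertible, so $B_i\,{}^tB_i=\alpha_i\cdot 1$ as well. We put

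$$B=\begin{pmatrix}B_1&B_2\\ B_2&C\end{pmatrix},\qquad C=-\alpha_2^{-1}\,B_2\,{}^tB_1\,B_2 .$$

We have ${}^tB_1B_2+{}^tB_2\,C=0$ and ${}^tC\,C=\alpha_1\cdot 1$. Hence ${}^tB\,B=(\alpha_1+\alpha_2)\cdot 1$, which completes the induction.

Finally we apply this to $v=(1,t_1,\dots,t_n)$. The matrix B(0) is orthogonal, and we replace B by $B(0)^{-1}B$.

**1.5. Remark.** For n = 1, 3, 7, one may take for B the multiplication by 1 + t in the complex numbers, the quaternions or the octonions. These are the Clifford matrices defining the Bott elements. By Hurwitz's theorem, no matrix of size n + 1 which is linear in (1, t) has this property for other values of n. Pfister's matrices have denominators, so they can only be used for t small. The next lemma, which is valid for every n, puts us in this situation.

**1.6. LEMMA.** *Let Z be a nonsingular algebraic subset of codimension n in a variety X. Let $\xi:X\to\mathbf R^n$ be a regular map which vanishes on Z and has rank n along Z. Then, for every δ > 0, there are regular maps $z:X\to\mathbf R^{n+1}$ and $\tau:X\to\mathbf R^n$ such that*

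$$|z|^2=1+|\tau|^2,\qquad |\tau|<\delta ,$$

*and such that $z/|z|$ represents the class* [Z, ξ].

*Proof.* We may assume that Z is not empty. Let $A=\mathcal R(X)$, let I be the ideal of Z and let J ⊂ I be the ideal generated by the components of ξ.

At a point of Z, these components belong to a regular system of parameters. They generate a prime ideal of height n in the local ring, so that I and J agree there. Consequently the ideal (J : I) has no zero on Z, which means that $(J:I)+I^2=A$. We can therefore choose e ∈ A with

$$eI\subset J\qquad\text{and}\qquad 1-e\in I^2 .$$

Let $g_1,\dots,g_k$ be generators of I, and put

$$g=g_1^4+\dots+g_k^4,\qquad a=|\xi|^2+g .$$

The function a is nonnegative and its zero set is exactly Z. We have

$$|\xi|^2-ae=(1-e)|\xi|^2-eg\ \in\ I^2J^2+eI^4\ \subset\ I^3J .$$

Hence we may write $|\xi|^2=ae+\langle r,\xi\rangle$, where the n components of r lie in $I^3$.

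Near any point of Z, the ideal I is generated by the components of ξ. Thus $|r|=O(|\xi|^3)$ there, whereas $a\ge|\xi|^2$. It follows that r/a, extended by 0 on Z, is a continuous map $X\to\mathbf R^n$. The function

$$b_0=e+\langle r/a,\xi\rangle$$

is therefore continuous. It is equal to 1 on Z and to $|\xi|^2/a$ outside Z. In particular $ab_0=|\xi|^2$ and $a+b_0>0$ everywhere. On Z′ we have $b_0=0$ and a > 0. According to 1.3, the map

$$p=\frac{(2\xi,\ b_0-a)}{a+b_0}:X\longrightarrow S^n$$

represents [Z, ξ].

We now replace $b_0$ by a regular function. Given ε > 0, choose a polynomial map $w:X\to\mathbf R^n$ with $|w-r/a|<\varepsilon$, and put

$$b=e+\langle w,\xi\rangle,\qquad \rho=r-aw .$$

These are regular, and they satisfy

$$|\xi|^2=ab+\langle\rho,\xi\rangle,\qquad |\rho|\le\varepsilon a,\qquad |b-b_0|\le\varepsilon|\xi| .$$

The first relation gives the identity

$$|2\xi-\rho|^2+(b-a)^2=4ab+|\rho|^2+(b-a)^2=(a+b)^2+|\rho|^2 .$$

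Since X is compact, a + b is positive for ε small. The maps

$$z=\frac{(2\xi-\rho,\ b-a)}{a+b},\qquad \tau=\frac{\rho}{a+b}$$

are then regular and satisfy $|z|^2=1+|\tau|^2$. When ε tends to 0, they converge uniformly to p and to 0 respectively. This proves the lemma.¹

**1.7. THEOREM.** *Let n + 1 be a power of* 2*, let X be a variety of any dimension and let $f:X\to S^n$ be a smooth map. The following conditions are equivalent:*

(a) *f is a limit of regular maps;*

(b) *f is homotopic to a regular map;*

(c) *the framed cobordism class of f contains a framed submanifold which is a nonsingular algebraic subset of X.*

*Proof.* The equivalence of (a) and (b) is theorem 1.2. The fiber of a regular map over a regular value is a nonsingular algebraic subset, so (b) implies (c).

Let us assume (c) and call Z the algebraic subset. Its framing is a basis $\theta_1,\dots,\theta_n$ of the conormal bundle. If $g_1,\dots,g_k$ generate the ideal of Z, their differentials span this bundle. By a partition of unity, we may write $\theta_j=\sum_i\lambda_{ji}\,dg_i$ with continuous functions $\lambda_{ji}$ on Z. We approximate them by polynomials $\mu_{ji}$ and put $\xi_j=\sum_i\mu_{ji}\,g_i$. Along Z, the framing dξ is close to the given one, hence homotopic to it. Thus ξ is regular and the class of f is [Z, ξ].

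Let B be the matrix of lemma 1.4. Choose δ > 0 such that its denominators have no zero in the ball |t| ≤ δ, and let z and τ be given by lemma 1.6. The map

$$F=B(\tau)^{-1}z=\frac{{}^tB(\tau)\,z}{1+|\tau|^2}$$

is regular, and $|F|^2=|z|^2/(1+|\tau|^2)=1$. The maps $B(\lambda\tau)^{-1}z$, for 0 ≤ λ ≤ 1, form a homotopy from z to F in $\mathbf R^{n+1}\setminus\{0\}$. Therefore F is a regular map $X\to S^n$ homotopic to f.

**1.8. THEOREM.** *If n + 1 is a power of* 2 *and X is a variety of dimension n, every smooth map $X\to S^n$ is a limit of regular maps.*

*Proof.* The fiber over a regular value is a finite set, which is a nonsingular algebraic subset of X. Condition (c) above is therefore satisfied.

**1.9.** For fibers of positive dimension, we use the following result. Call a class in the unoriented bordism group of X *algebraic* if it is represented by a regular map from a variety to X. Benoist [1] has proved that *a closed smooth submanifold M of X with 2 dim M < dim X, whose bordism class is algebraic, can be approximated by nonsingular algebraic subsets of X.*² Such an approximation is isotopic to M. In particular, a framing of M can be transported to it without changing the framed cobordism class.

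**1.10. THEOREM.** *Let n + 1 be a power of* 2*.*

(i) *If* dim X < 2n*, a smooth map $X\to S^n$ is a limit of regular maps if and only if the bordism class in X of its fiber over a regular value is algebraic.*

(ii) *If m < 2n, every smooth map $S^m\to S^n$ is a limit of regular maps. In particular, for every k < n, each element of the k-th stable homotopy group of spheres is represented by a regular map $S^{n+k}\to S^n$.*

*Proof.* The fiber M has dimension dim X − n, so the hypothesis of (i) means that 2 dim M < dim X. The assertion then follows from 1.7 and 1.9.

In (ii), the case m < n is trivial and the case m = n is contained in 1.8. If m > n, the fiber M is stably parallelizable of positive dimension, so it is an unoriented boundary. Its inclusion in $S^m$ is null-homotopic. Its bordism class is therefore 0, and (i) applies. The last assertion follows from Freudenthal's suspension theorem.

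## 2. Filtration by the powers of ω and parity of the degree.

**2.1.** In this section, cohomology has coefficients in **Z**/2 and G is the group of order 2. If G acts freely on a space Y, we denote by $\omega\in H^1(Y/G)$ the class of the double covering. The images of the cup-products with the powers of ω form a decreasing filtration

$$F_k=\omega^k\cdot H^*(Y/G).$$

Its *length* h(Y) is the least k such that $F_k=0$, that is, such that $\omega^k=0$. If there is an equivariant map Y → Y′, then h(Y) ≤ h(Y′).

For a projective scheme W over **R**, we apply this to

$$W^\circ=W(\mathbf C)\setminus W(\mathbf R)$$

with complex conjugation. In that case, ω is the topological image of the symbol {−1} of Milnor's K-theory mod. 2.

We identify $S^1$ with $\mathbf P^1(\mathbf R)$, and $S^n$ with the real locus of the quadric

$$Q_n:\quad x_0^2+\dots+x_n^2=x_{n+1}^2 .$$

From now on, s is the integer defined by $2^{s-1}\le n<2^s$. The next two lemmas compare the filtrations for the torus and for the sphere.

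**2.2. LEMMA.** *If W is a closed subscheme of $(\mathbf P^1)^N$, then h(W°) ≤ N.*

*Proof.* On $\mathbf P^1(\mathbf C)$, the function

$$[u:v]\longmapsto \frac{\operatorname{Im}(u\bar v)}{|u|^2+|v|^2}$$

changes sign under conjugation and vanishes exactly at the real points. Taking it on each factor, we get a map $W^\circ\to\mathbf R^N\setminus\{0\}$ which is equivariant for the antipodal involution. Hence ω is induced from the real projective space of dimension N − 1, and $\omega^N=0$.

**2.3. LEMMA.** *We have $h(Q_n^\circ)\ge 2^s-1$.*

*Proof.* The section of $Q_n$ by the hyperplane $x_{n+1}=0$ has no real point. Its complex points are the lines [u + iv], where u and v are orthogonal vectors of $\mathbf R^{n+1}$ with the same nonzero length. They correspond to the oriented planes, and conjugation reverses the orientation. The quotient by G is thus the Grassmannian $G_2(\mathbf R^{n+1})$, and ω restricts to the class $w_1$ of the tautological bundle.

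It remains to check that $w_1^{2k}\ne0$ for $k=2^{s-1}-1$, which is known [6]. Since k + 2 ≤ n + 1, we may restrict to $G_2(\mathbf R^{k+2})$, a closed manifold of dimension 2k. By Pieri's formula, the value of $w_1^{2k}$ on it is the number mod. 2 of standard tableaux of shape 2 × k. This is the Catalan number $C_k$. The recursion $C_{m+1}=\sum_i C_iC_{m-i}$ gives $C_{2j+1}\equiv C_j^2$ mod. 2. Since $C_0=1$, the number $C_k$ is odd when k + 1 is a power of 2.

**2.4. THEOREM.** *Let X be a variety of dimension n. Suppose that X = W(**R**), where W is a reduced projective scheme over **R** in which X is Zariski dense. If there is a regular map $f:X\to S^n$ of odd degree,³ then*

$$h(W^\circ)\ge 2^s-1 .$$

*In particular, if X is a nonsingular algebraic subset of $T^N$ with $N\le 2^s-2$, every regular map $X\to S^n$ has even degree.*

*Proof.* The map f extends to a morphism $U\to Q_n$, where U is a smooth Zariski open subset of W containing X. We apply Hironaka's theorem [7] to the closure of its graph. This gives a smooth projective scheme V of pure dimension n and morphisms

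$$\pi:V\longrightarrow W,\qquad \varphi:V\longrightarrow Q_n ,$$

such that π is an isomorphism over U and φ extends f. Since W(**R**) is contained in U, we have $V(\mathbf R)=\pi^{-1}(X)=X$. Hence π sends V° to W°, and h(V°) ≤ h(W°).

Let D be the degree of $\varphi:V(\mathbf C)\to Q_n(\mathbf C)$. The critical values of φ lie in a proper Zariski closed subset, and $S^n$ is Zariski dense in $Q_n$. We may therefore choose a real regular value of φ. Its fiber has D points, and the non-real ones come in conjugate pairs. So D is congruent mod. 2 to the degree of f, and is odd.

Now put $Y=\varphi^{-1}(Q_n^\circ)$. This is an open subset of V°, because φ sends real points to real points. The induced map

$$\psi:Y/G\longrightarrow Q_n^\circ/G$$

is a proper map between manifolds of dimension 2n without boundary, and its general fiber has D points. Poincaré duality mod. 2 defines a Gysin homomorphism $\psi_*$, and the projection formula shows that $\psi_*\psi^*$ is multiplication by D. It follows that $\psi^*$ is injective. Since it preserves ω, we obtain

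$$2^s-1\le h(Q_n^\circ)\le h(Y)\le h(V^\circ)\le h(W^\circ).$$

For the last assertion, we take for W the Zariski closure of X in $(\mathbf P^1)^N$ and use lemma 2.2.

**2.5. THEOREM.** *For an integer n ≥ 1, the following conditions are equivalent:*

(a) *n + 1 is a power of* 2*;*

(b) *for every variety X of dimension n, every smooth map $X\to S^n$ is a limit of regular maps;*

(c) *there is a regular map $T^n\to S^n$ of odd degree.*

*Proof.* By theorem 1.8, (a) implies (b). If (b) holds, we approximate a smooth map $T^n\to S^n$ of degree one and get (c). Finally, if n + 1 is not a power of 2, then $n\le 2^s-2$. Theorem 2.4, with $X=T^n$ and N = n, then shows that (c) is false.

**2.6.** The obstruction is not due to the topology of the torus. Suppose that n is odd and that n + 1 is not a power of 2, so that $n+1\le2^s-2$. The function $x^2/(1+x^2)$ is regular on $\mathbf P^1(\mathbf R)$ and takes the value 1 at infinity. The equation

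$$\sum_{i=0}^n\frac{x_i^2}{1+x_i^2}=\frac12$$

therefore defines an algebraic subset Σ of $T^{n+1}$ which is contained in $\mathbf R^{n+1}$. The differential of the left-hand side does not vanish on Σ, so Σ is nonsingular. The substitution $x_i\mapsto x_i/\sqrt{1+x_i^2}$ is a diffeomorphism from Σ onto a round sphere. According to theorem 2.4, every regular map $\Sigma\to S^n$ has even degree. In particular, none is a homotopy equivalence.

Conversely, let v be a polynomial approximation of a map $\Sigma\to S^n$ of degree d, and let $e_0$ be a fixed unit vector. Since n is odd, the regular map $x\mapsto\sigma_{v(x)}(e_0)$ has degree ±2d, with a sign independent of d (this device comes from [3]). By theorem 1.2, *the limits of regular maps $\Sigma\to S^n$ are exactly the smooth maps of even degree.* The same statement holds for $T^n$, with the same proof.

**2.7. Remark.** For n ≡ 1 mod. 4 and n ≥ 5, the result for the torus can be checked with Bott elements. Let Λ be the field of real numbers if n ≡ 1 mod. 8, and the quaternions if n ≡ 5 mod. 8. We write $K_\Lambda$ for the topological K-theory of Λ-vector bundles. The generator β of $\widetilde K_\Lambda(S^n)=\mathbf Z/2$ comes from $K_0(\mathcal R(S^n)\otimes\Lambda)$, by [13].

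By localization and the projective bundle theorem, $K_0(\mathcal R(T^n)\otimes\Lambda)$ is generated by the products $[\Lambda]\cdot\prod_{i\in E}(L_i-1)$. Here $L_i$ is the Möbius bundle on the i-th factor and E is a subset of {1, …, n}. In the decomposition

$$K_\Lambda(T^n)=\bigoplus_E\widetilde K_\Lambda(S^{|E|}),$$

each of these products lies in the summand indexed by E. The top one vanishes, because the cube of the generator of $\widetilde{KO}(S^1)$ is 0. A map of degree d sends β to dβ in the top summand, so d is even if the map is regular.

This argument gives nothing for n ≡ 3 mod. 4, since the reduced real, complex and quaternionic K-groups of $S^n$ all vanish. The filtration of 2.1 is what separates, for instance, the dimensions 11 and 15.

**2.8.** Two questions remain. The first concerns an individual variety, when n is odd and n + 1 is not a power of 2. We do not know whether the inequality $h(W^\circ)\ge2^s-1$, for all the smooth projective models W of X, is sufficient for the existence of a regular map of odd degree.

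The second concerns maps between spheres, where one expects every homotopy class to be regular [4]. Theorem 1.10 proves this only when n + 1 is a power of 2 and m < 2n. For these values of n and arbitrary m, theorem 1.7 reduces the problem to finding algebraic representatives of framed submanifolds of $S^m$. For the other values of n, theorem 2.5 shows that the analog of 1.7 is false for general X, so a proof would have to use the special geometry of the source.

---

¹ The map p is a continuous rational version of Pontryagin's construction, of the kind introduced by Kucharz [9]. The new point is the exact identity satisfied by its regular approximation z.

² The theorem is stated in [1] for the real locus of a smooth projective scheme over **R**. Every variety is of this form, by resolution of singularities.

³ The degree mod. 2 is the number of points in the fiber over a regular value, so X need not be connected or orientable. Powers of 2 already occur in Wood's work [14] on polynomial maps between spheres, through Pfister's theorem on levels. Powers of ω are used to study sums of squares in [5].

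**References**

[1] O. Benoist. On the subvarieties with nonsingular real loci of a real algebraic variety. Geom. Topol. 28 (2024).

[2] J. Bochnak, M. Coste and M.-F. Roy. Real algebraic geometry. Ergebnisse der Mathematik 36, Springer (1998).

[3] J. Bochnak and W. Kucharz. Realization of homotopy classes by algebraic mappings. J. reine angew. Math. 377 (1987).

[4] J. Bochnak and W. Kucharz. On approximation of maps into real algebraic homogeneous spaces (with an appendix by J. Kollár). J. Math. Pures Appl. 161 (2022).

[5] O. Benoist. On Hilbert's 17th problem in low degree. Algebra Number Theory 11 (2017).

[6] H. Hiller. On the height of the first Stiefel-Whitney class. Proc. Amer. Math. Soc. 79 (1980).

[7] H. Hironaka. Resolution of singularities of an algebraic variety over a field of characteristic zero. Ann. of Math. 79 (1964).

[8] M. Karoubi. Periodicity of Hermitian K-theory and Milnor's K-groups. arXiv (2005).

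[9] W. Kucharz. Rational maps in real algebraic geometry. Adv. Geom. 9 (2009).

[10] J.-L. Loday. Applications algébriques du tore dans la sphère et de $S^p\times S^q$ dans $S^{p+q}$. Lecture Notes in Math. 342, Springer (1973).

[11] J. Milnor. Topology from the differentiable viewpoint. University Press of Virginia (1965).

[12] A. Pfister. Zur Darstellung von −1 als Summe von Quadraten in einem Körper. J. London Math. Soc. 40 (1965).

[13] R. G. Swan. Topological examples of projective modules. Trans. Amer. Math. Soc. 230 (1977).

[14] R. Wood. Polynomial maps from spheres to spheres. Invent. Math. 5 (1968).
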